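\documentclass[oneside,a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{property}[thm]{Property}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\rG}{\mathrm{G}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\JH}{\mathrm{JH}}
\newcommand{\Adm}{\mathrm{Adm}}
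\newcommand{\Mloc}{M^{\mathrm{loc}}}
\newcommand{\rbar}{\overline{r}}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\tld}[1]{\widetilde{#1}}
\newcommand{\ovl}[1]{\overline{#1}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ann}{Ann}

\title[$K_1$-invariants at split and inert primes]{Locality of $K_1$-invariants for definite $U(3)$ at split and inert primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $H$ be a definite unitary group in three variables attached to a CM extension $F/F^+$, and let $p$ be unramified in $F$. Under a genericity hypothesis at $p$ and standard hypotheses elsewhere, we prove that the invariants of a mod $p$ Hecke eigenspace under the first congruence subgroup are determined, up to multiplicity, by the Galois representation at $p$. The places above $p$ may be inert in $F$, so that the local group is $U(2,1)$, and the Galois representation may be wildly ramified. Le, Le Hung and Morra had treated the split, tame case. We show more precisely that the entire patched module at this level is a local object. The proof glues the tame types one at a time, in an order for which the gluing is unique.
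\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The main result}

This paper concerns mod $p$ automorphic forms of first congruence level on definite unitary groups in three variables, at primes that need not split in the CM field.

Let $F/F^+$ be a CM extension, let $p$ be a prime unramified in $F$, and let $H_{/F^+}$ be the unitary group of a totally definite hermitian space of dimension three. At a place $v\mid p$ of $F^+$, the group $H$ is $\GL_3$ if $v$ splits in $F$, and the unramified group $U(2,1)$ if $v$ is inert. Fix a hyperspecial subgroup $K\subset H(F^+\otimes\Q_p)$ with first congruence subgroup $K_1$, and put
\[
\rG=K/K_1=\prod_{v\text{ split}}\GL_3(k_v)\times\prod_{v\text{ inert}}U_3(k_v).
\]
Let $\F/\F_p$ be a large finite extension, $\cO=W(\F)$ and $E=\cO[1/p]$. Fix a level $U^p=\prod_{v\nmid p}U_v$ and a smooth representation $\mathcal W=\bigotimes\mathcal W_v$ of $U^p$ on a finite free $\cO$-module. For an $\cO$-module $A$, let $S(A)$ be the space of smooth algebraic modular forms on $H$ of level $U^p$ away from $p$, with coefficients in $\mathcal W\otimes A$. Let $\fm$ be a maximal ideal, in the support of $S(\F)$, of the Hecke algebra at the good split places. Let $\rbar:G_F\to\GL_3(\F)$ be the associated representation, twisted so that $\rbar^c\cong\rbar^\vee$. We assume that $\rbar$ is absolutely irreducible. It then extends to an $L$-homomorphism on $G_{F^+}$, whose restrictions to the decomposition groups above $p$ we denote collectively by $\rhobar$.

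One expects that $\pi(\rbar)=S(\F)[\fm]$ is a sum of copies of a representation depending only on $\rhobar$. For forms of $\GL_2$ and generic $\rhobar$, this is known after taking $K_1$-invariants \cite{EGS,HW,LMS,Le,BHHMS}. In three variables, when all places above $p$ split, the Serre weights and the lattices in a single tame type were determined in \cite{LLLM2,Wild}. Le, Le Hung and Morra \cite{LLM} then proved that $\pi(\rbar)^{K_1}$ is determined by $\rhobar$ when all places above $p$ split, $\rhobar$ is tame and $11$-generic, and the level is minimal. At inert places the closest result we know of is that of Kozio{\l} and Morra \cite{KM}, who determine the Serre weights of tame parameters in two variables.

We prove locality with no splitting or tameness hypothesis, and we prove it integrally. Let $R$ be the completed tensor product of the lifting rings of the components of $\rhobar$. Let $\bT$ be the Hecke algebra acting faithfully on $S(E/\cO)^{K_1}_\fm$. The Galois representation over $\bT$ makes it an $R$-algebra.

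\begin{thm}\label{thm:main}
Suppose that
\begin{itemize}
\item $\rbar|_{G_{F(\zeta_p)}}$ is absolutely irreducible;
\item $\rhobar$ is $11$-generic at the split places and $15$-generic at the inert places; and
\item the level $(U^p,\mathcal W)$ is unobstructed \textup{(}Definition \ref{def:unob}\textup{)}.
\end{itemize}
Then there are an $R[\rG]$-module $\Mloc$, depending only on $\rhobar$, and an integer $d\geq1$ such that
\[
\big(S(E/\cO)^{K_1}_\fm\big)^\vee\cong(\Mloc\otimes_R\bT)^{\oplus d}
\]
as $\bT[\rG]$-modules. In particular, with $D_0(\rhobar)=(\Mloc\otimes_R\F)^\vee$,
\[
\pi(\rbar)^{K_1}\cong D_0(\rhobar)^{\oplus d}.
\]
The socle of $D_0(\rhobar)$ is $\bigoplus_{\kappa\in W(\rhobar)}\kappa$, where $W(\rhobar)$ is the set of geometric weights of Proposition \ref{prop:geom}.
\end{thm}

\begin{rmk}
\begin{enumerate}
\item Minimal levels are unobstructed. So is every level for which $H^2(G_{F^+_v},\mathrm{ad}\,\rbar)=0$ at the bad places $v\nmid p$.
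\item Our uniqueness theorem (Theorem \ref{thm:unique}) applies to the patched module of \cite{LLM}, so in their situation $D_0(\rhobar)$ is the representation constructed there. It also gives the local characterization of the patched projective covers that is left open in \cite[\S1.2]{LLM}.
\item Specializing at a point of $\bT$ of characteristic zero shows that the lattice cut out in a tame type depends only on the local Galois representation. This is Breuil's lattice conjecture, now including $U(2,1)$.
\item We do not treat primes that ramify in $F$. At obstructed levels we prove only that the set of Serre weights is $W(\rhobar)$. We construct $D_0(\rhobar)$ locally (Remark \ref{rmk:construct}) but, unlike \cite{LLM} in the split tame case, we do not compute its Jordan--H\"older multiplicities beyond the socle.
\end{enumerate}
\end{rmk}

\subsection{Methods}

The argument of \cite{LLM} counts generators of patched projective covers, using tilting modules and equations for multitype deformation rings. We instead show that two patched modules $M$ and $M'$ of the same rank are isomorphic.

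The first step concerns a single type $\tau$. We show that a suitable lattice in $\sigma(\tau)$ patches to a free module. For split places and rank one this is a theorem of \cite{LLLM2,Wild}. Our proof, which works in any rank, follows the determinant of a set of sections from one component of the special fibre to the next. As in \cite{EGS,LLLM2}, the other patched lattices are then determined by their generic stalks. At an inert place, the required geometry is obtained from that of $\GL_3$ by taking fixed points of an involution. This is a variant of the use of self-dual Kisin modules in \cite{KM}.

The second step is to glue. Fibre products of patched modules appear in \cite{EGS,LLM}; the new point is the order in which they are formed. Types correspond to tuples of alcoves, and we order them by a generic linear form, in imitation of the Verma flags of projective $G_1T$-modules \cite{AJS}. Using the self-duality of $\cO[\rG]$, in the manner of Plesken \cite{Ple}, we compute exactly the congruences between a type and its predecessors. The answer is an ideal generated by one idempotent, as in a quasi-hereditary order \cite{CPS}. On the deformation space this ideal defines a Cohen--Macaulay divisor, and it follows that any two gluings differ by an automorphism.

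Two inputs need new proofs at inert places. One is the position of the lattices in a Deligne--Lusztig representation of $U_3(k)$, which we obtain by patching auxiliary automorphic inductions. The other is the support of a patched Serre weight when $\rhobar$ is wild. This is found in \cite{Wild} by weight cycling on $\GL_3$. We use instead a single function on a multitype deformation space.

\subsection{Outline}
Section \ref{sec:prelim} sets up the combinatorics of types and weights. Sections \ref{sec:geom} and \ref{sec:lat} contain the geometry and the integral representation theory. Section \ref{sec:patch} determines the patched module of one type. Section \ref{sec:loc} proves the uniqueness theorem and deduces Theorem \ref{thm:main}.

\subsection{Notation}
We take $\F$ so large that $E$ splits $\rG$ and receives all embeddings of $F$ into $\ovl\Q_p$. Put $\Lambda=\cO[\rG]$. Let $T\subset\GL_3$ be the diagonal torus, $W_a\subset\tld W$ the affine and extended affine Weyl groups, and $w_0$ the longest Weyl element. Put $\eta=(1,0,-1)$, and let $\Adm(\eta)$ be the admissible set. Our Galois representations have Hodge--Tate weights $\eta$. Apart from this cyclotomic twist, our conventions are those of \cite{LLM}. If $N$ is a reflexive sheaf on a normal scheme and $B$ is a Weil divisor, then $N(B)$ denotes the reflexive twist.

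\section{Preliminaries}\label{sec:prelim}

\subsection{Tame types}
For each $v\mid p$ choose a place $\tld v\mid v$ of $F$, and put $f_v=[F^+_v:\Q_p]$. Index the embeddings of $F_{\tld v}$ cyclically by powers of Frobenius, and let $\cJ_v=\{0,\dots,f_v-1\}$. This is all of the embeddings if $v$ is split, and half of them if $v$ is inert. Put $\cJ=\coprod_v\cJ_v$ and $f=\#\cJ$. Then $\rG=G_0(\F_p)$ for a form $G_0$ of $\GL_3^\cJ$. We write $\pi$ for the automorphism by which Frobenius acts on its based root datum.

An element $\tld w=t_\mu s\in\tld W^\cJ$ is \emph{$N$-deep} if $N<\langle\mu_j,\alpha^\vee\rangle<p-N$ for all $j$ and all positive roots $\alpha$. We use the same term for $\mu$. To $\tld w$ is attached a Deligne--Lusztig representation $R_s(\mu)$ of $\rG$ \cite[\S9.2]{GHS}. To it is also attached a tame inertial type for each $F_{\tld v}$. For split $v$ this is the usual type $\tau(s_v,\mu_v)$. For inert $v$ it is the type of the \emph{double} of $\tld w_v$, defined by
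\[
(s_{j+f_v},\mu_{j+f_v})=(w_0s_jw_0,-w_0\mu_j).
\]
Doubling corresponds to composing a character of a maximal torus with the norm, that is, to Shintani base change.

We say that $\rhobar$ is \emph{$N$-generic at $v$} if the restriction to inertia of $(\rbar|_{G_{F_{\tld v}}})^{\mathrm{ss}}$ is the reduction of the type of an $N$-deep element. \emph{From now on $\rhobar$ is $11$-generic at every $v\mid p$}, and we fix a corresponding element $\tld w(\rhobar)$. A \emph{type} $\tau$ will mean a $2$-deep element $\tld w(\tau)\in\tld w(\rhobar)W_a^\cJ$. We write $\sigma(\tau)$ for its Deligne--Lusztig representation, which is irreducible, and $\JH(\tau)$ for the set of constituents of its reduction.

\subsection{Combinatorics of types and weights}\label{sec:comb}
The weight lattice of $\mathrm{SL}_3$ is the set of vertices of a tiling of the plane by equilateral triangles, the alcoves. The \emph{apexes} of a triangle are the remaining vertices of its three neighbours. Acting on the base alcove, we identify $\tau$ with a tuple of triangles $(\Delta_j(\tau))_{j\in\cJ}$. We define $\Delta_j(\rhobar)$ in the same way.

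A \emph{label} is a vertex of the tiling, marked either \emph{upper} or \emph{lower}. Two labels are \emph{adjacent} if their marks differ and their vertices are equal or joined by an edge. We write $y\preceq x$ if $y=x$, or if $x$ is upper and $y$ is the lower label at the same vertex.

For a triangle $\Delta$, let $\Sigma(\Delta)$ consist of the upper labels at its vertices and the lower labels at its vertices and apexes. We say that $\Delta$ \emph{contains} these nine labels. The lower labels at the vertices are \emph{inner}. The other six are \emph{outer}, and they form a hexagon. Let $\delta$ be the graph distance on $\Sigma(\Delta)$, and put $\delta_x=\delta(x,\cdot)$. Let $\Sigma^?(\Delta)$ be obtained from $\Sigma(\Delta)$ by exchanging the marks.

The triangles containing an upper label at $\omega$ have barycentres $\omega-\alpha/3$, where $\alpha$ runs over the roots. Those containing a lower label at $\omega$ have barycentres $\omega-\alpha/3$ and $\omega-2\alpha/3$. The following facts are read off from this.
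\begin{itemize}
\item[(C1)] If $x^+,x^-$ are opposite outer labels of $\Delta$, then $\delta_{x^+}+\delta_{x^-}=3$, and no other triangle contains both.
\item[(C2)] If $y$ is contained in every triangle that contains $x$, then $y\preceq x$.
\item[(C3)] Let $\lambda$ be a generic linear form on the plane, evaluated on triangles at their barycentres. Let $x^+$ be the outer label of $\Delta$ in the direction of the root that maximizes $\lambda$, and let $x^-$ be its opposite. Then $\Delta$ is the unique minimum of $\lambda$ among triangles containing $x^+$, and the unique maximum among those containing $x^-$.
\end{itemize}

We extend these notions to $\cJ$-tuples. The words upper, outer and opposite, and the relation $\preceq$, apply coordinatewise. Two tuples are adjacent if they differ in one coordinate only and are adjacent there. The distance $\delta$ is the sum of the distances.

\begin{prop}\label{prop:JH}
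Tuples of labels with $0$-deep vertices parametrize distinct Serre weights of $\rG$, in such a way that the reduction of each $\sigma(\tau)$ is multiplicity free and $\JH(\tau)=\prod_j\Sigma(\Delta_j(\tau))$. Every irreducible $E[\rG]$-module whose reduction contains such a weight with $6$-deep vertices is of the form $\sigma(\tau)$.
\end{prop}

\begin{proof}
The tuple with vertices $\omega$ corresponds to $F(\pi^{-1}(\tld w_1)\cdot(\omega-\eta))$. Here $\tld w_1$ carries the base alcove to the restricted alcove given by the marks, and $t_\omega\tld w_1\in\tld w(\rhobar)W_a^\cJ$. Jantzen's generic decomposition pattern holds for $2$-deep elements and every form $G_0$, by \cite[Theorem 1.1]{DL}. It says that the constituents of $\ovl R_s(\mu)$ are the weights $F(\pi^{-1}(\tld w_1)\cdot(\mu+s\nu-\eta))$, where $t_\nu\tld w_1$ runs over the alcoves of the constituents of a baby Verma module. This set of alcoves does not depend on $\pi$. The first assertion is therefore the same computation as for $\GL_3$, which is in \cite[\S2]{LLLM2}.

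For the second, the character of a projective cover vanishes off the semisimple elements. It is thus a combination of Deligne--Lusztig characters, involving only those whose reduction involves the given weight. These are $2$-deep; see \cite{DL}, and compare \cite[\S2.3]{MLM}.
\end{proof}

\section{Geometry of deformation rings}\label{sec:geom}

\subsection{A single type}
For $\tld w(\tau)\in\tld w(\rhobar)\Adm(\eta)^\cJ$, let $R^\tau$ be the largest quotient of $R$ over which the restrictions to the groups $G_{F_{\tld v}}$ factor through the potentially crystalline lifting rings of weight $\eta$ and type $\tau$. Put $X_\tau=\Spec R^\tau$. Let $\cT$ be the set of these types with $R^\tau\neq0$, and assume that it is nonempty. Members of $\cT$ are $9$-deep, and their weights are $7$-deep. When a coordinate $j$ is understood, $\kappa[x]$ denotes the tuple $\kappa$ with its $j$-th entry replaced by $x$.

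\begin{prop}\label{prop:geom}
There are subsets $W_j\subset\Sigma^?(\Delta_j(\rhobar))$, and distinct regular closed subschemes $C_\kappa\subset\Spec R/p$ indexed by $\kappa\in W(\rhobar)=\prod_jW_j$, with the following properties.
\begin{enumerate}
\item Each $W_j$ is connected. If $\rhobar$ is tame, then $W_j=\Sigma^?(\Delta_j(\rhobar))$.
\item A type $\tau$ lies in $\cT$ if and only if $W_\tau=\JH(\tau)\cap W(\rhobar)$ is nonempty. In that case $X_\tau$ is $\cO$-flat, normal and Cohen--Macaulay, with regular generic fibre. Its special fibre is reduced, with components $C_\kappa$ for $\kappa\in W_\tau$.
\item If $\kappa,\kappa'$ are adjacent, then $D_{\kappa,\kappa'}=C_\kappa\cap C_{\kappa'}$ is a regular divisor in both. Other pairs of components meet in codimension at least two.
\item If $\tau\in\cT$ and $u,u'$ are upper labels of $\Delta_j(\tau)$, then the divisor $\sum_{\kappa\in W_\tau}\frac12(\delta_u-\delta_{u'})(\kappa_j)\,C_\kappa$ on $X_\tau$ is principal.
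\item Let $\kappa,\kappa'\in W_\tau$ be adjacent in the coordinate $j$, with $\kappa_j=u$ upper and $\kappa'_j=l$ lower. Put $D=D_{\kappa,\kappa'}$, and regard divisors involving a weight outside $W(\rhobar)$ as zero.
\begin{enumerate}
\item If $(\nu,\nu')$ is obtained by moving $(\kappa,\kappa')$ one step in another coordinate, then $D_{\kappa,\nu}|_D=D_{\kappa',\nu'}|_D$.
\item If $u'\neq u$ is an upper label of $\Delta_j(\tau)$ adjacent to $l$, then
\[
D_{\kappa',\kappa[u']}|_D=\sum_{l'}D_{\kappa,\kappa[l']}|_D,
\]
where $l'\neq l$ runs over the common neighbours of $u$ and $u'$.
\end{enumerate}
\end{enumerate}
\end{prop}

\begin{proof}
The assertions pass to completed tensor products, so we treat one place $v$.

\emph{Step 1: local models for $\GL_3$.} Let $\cJ'$ be the set of all embeddings of $F_{\tld v}$. Let $\cX^\tau$ be the stack of potentially crystalline representations of $G_{F_{\tld v}}$ of weight $\eta$ and type $\tau$. Write $z$ for the Breuil--Kisin variable, and $(t_\mu s)^*=s^{-1}z^\mu$. We use the following facts, valid for $4$-deep $\tau$; see \cite[\S\S3.2--3.3]{Wild} and \cite[\S3.1]{LLM}.
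\begin{itemize}
\item[(i)] The stack $\cX^\tau$ is flat, normal and Cohen--Macaulay, with reduced special fibre. It is a closed substack of the stack of \'etale $\varphi$-modules. It contains $\rhobar^{\mathrm{ss}}$ if and only if $\tld w(\tau)\in\tld w(\rhobar)\Adm(\eta)^{\cJ'}$.
\item[(ii)] In that case an open neighbourhood of $\rhobar^{\mathrm{ss}}$ has the form $[\tld U/T^{\cJ'}]$, where $\tld U$ is a closed formal subscheme of a product $\prod_{j\in\cJ'}U_j$ of standard open cells. A point $(A^{(j)})_j$ corresponds to the $\varphi$-module with matrices $(z+p)^{-1}A^{(j)}\tld w(\tau)_j^*$. Both $A^{(j)}$ and $(z+p)^2(A^{(j)})^{-1}$ are polynomial and upper triangular modulo $z$, and $\det A^{(j)}$ is a unit times $(z+p)^3$.
\item[(iii)] The special fibre of $\tld U$ is a product over $j$. The $j$-th factor is a $T$-torsor over the part of $\bigcup_{x\in\Sigma(\Delta_j(\tau))}Y_x$ in the open cell of the affine flag variety centred at $\tld w(\rhobar)_j^*$. The threefolds $Y_x$ do not depend on $\tau$, and neither does the component of the Emerton--Gee stack given by $\prod_jY_{\kappa_j}$. The variety $Y_x$ meets the cell if and only if $x\in\Sigma^?(\Delta_j(\rhobar))$. Tame representations correspond to the centre.
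\item[(iv)] As $x$ runs around the hexagon of outer labels, the generic shape of $A^{(j)}$ on $Y_x$ runs around the hexagon of translations by permutations of $(2,1,0)$. If $x$ is inner, the diagonal of $A^{(j)}|_{z=0}$ vanishes on $Y_x$.
\end{itemize}
If $\rhobar$ lies in $\cX^\tau$, then it lies in the neighbourhood in (ii), because it specializes to $\rhobar^{\mathrm{ss}}$. Let $W_j$ be the set of $x$ such that $Y_x$ passes through the $j$-th coordinate of this point.

\emph{Step 2: the nine components.} The equations of the $Y_x$ in the cell are given in \cite{Wild} and collected in the tables of minimal primes in \cite[Appendix A]{LLM}. The first of those tables lists eight components, and the ninth is obtained by the symmetry of order three. In the notation there, put
\[
(x_0,x_1,x_2,y_0,y_1,y_2)=(c_{13},d_{21},d_{32},d_{31},c_{12},c_{23}),
\]
and normalize the units $d^*_{ii}$ to $1$. Let $\{a,b,c\}=\{0,1,2\}$. The nine components map isomorphically onto the following subvarieties of $\A^6$.
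\begin{itemize}
\item The lower labels give the coordinate subspaces $L_a$ with coordinates $x_b,x_c,y_a$.
\item The upper labels at the apexes give the coordinate subspaces $V_a$ with coordinates $x_a,y_b,y_c$.
\item The upper labels at the vertices give graphs $Q_n$ ($n=0,1,2$), with equations $y_a=\lambda_{an}x_bx_c$ for all $a$. For each $a$, the three constants $\lambda_{an}$ are distinct.
\end{itemize}
The remaining coordinates of the cell vanish wherever two of these images meet. The two-dimensional intersections are $Q_n\cap L_a$, cut out by $x_a$ in $Q_n$ and by $y_a-\lambda_{an}x_bx_c$ in $L_a$, and $V_b\cap L_a$, cut out by $y_c$ in $V_b$ and by $x_c$ in $L_a$. These are the adjacent pairs. All other intersections lie in the coordinate axes. This gives (3).

The components through a nonzero point of the $x_a$-axis are $Q_0,Q_1,Q_2,L_b,L_c,V_a$. Those through a nonzero point of the $y_a$-axis are $L_a,V_b,V_c$. Both sets are connected, which gives (1).

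Assertion (5a) follows from the product structure. For (5b), let $l$ correspond to $L_a$. According as $(u,u')$ corresponds to $(Q_n,Q_{n'})$, $(Q_n,V_b)$ or $(V_b,Q_n)$, both sides are cut out by $x_bx_c$, by $x_c$ or by $y_a$. Two apexes are never joined by an edge, so the only remaining case is $u'\notin\Sigma^?(\Delta_j(\rhobar))$. Then $u'$ is adjacent to at most one lower label of $\Sigma^?(\Delta_j(\rhobar))$, and both sides vanish.

\emph{Step 3: split places.} Here $X_\tau$ and the completion of $\tld U$ agree up to formal variables. So (2) follows from Step 1 and \cite{Kis}. Let $h_{j,1},h_{j,2},h_{j,3}$ be the diagonal entries of $A^{(j)}|_{z=0}$, which are elements of $R^\tau$ defined up to units. Each divides $p^2$, and their product is a unit times $p^3$. By (iv), all three have order one along $C_\kappa$ if $\kappa_j$ is inner. If $\kappa_j$ is outer, their orders are the corresponding permutation of $(2,1,0)$.

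Thus the order of $h_{j,i}/p$ is zero on inner labels, and has the pattern $(1,1,0,-1,-1,0)$ around the hexagon. The three functions $h_{j,i}/p$ and their inverses give all six rotations of this pattern. So do the six functions $\frac12(\delta_u-\delta_{u'})$ with $u\neq u'$. This proves (4).

\emph{Step 4: inert places.} The functor $r\mapsto r^{c,\vee}$ preserves $\cX^\tau$. On \'etale $\varphi$-modules it exchanges the components $j$ and $j+f_v$ and dualizes. Since $\tld w(\tau)$ and $\tld w(\rhobar)$ are doubles, it is induced by the involution
\[
\theta(A)^{(j)}=(z+p)^2\,w_0\,{}^t(A^{(j+f_v)})^{-1}w_0
\]
of $\prod_jU_j$. Here we use that the open cells are translates of the negative loop group of \cite[\S3.2]{MLM}, which is stable under $g\mapsto w_0{}^tg^{-1}w_0$. Hence $\theta$ preserves $\tld U$.

A lift of the $L$-homomorphism is a lift $r$ of its restriction to $G_{F_{\tld v}}$, together with a compatible symmetric isomorphism $r\cong r^{c,\vee}$. In the presentation (ii), such an isomorphism is an element $t\in T^{\cJ'}$ carrying $A$ to $\theta(A)$ and satisfying $t\theta(t)=1$. Now $\theta$ permutes the factors of $T^{\cJ'}$ freely. So $t$ can be made trivial by a change of basis, which is unique up to $(T^{\cJ'})^\theta\cong T^{\cJ_v}$. It follows that $X_\tau$ agrees, up to formal variables, with a completion of the fixed locus $\tld U^\theta$.

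The involution exchanges the factors $j$ and $j+f_v$ in (iii). The special fibre of $\tld U^\theta$ is therefore the product of the factors indexed by $j\in\cJ_v$. It is reduced and Cohen--Macaulay, its components are independent of $\tau$, and Step 2 applies to it.

Its generic points lie in the smooth locus of $\tld U\to\mathrm{Spf}\,\cO$. As $p\neq2$, the fixed locus is smooth over $\cO$ at these points. So the special fibre of the flat closure of $\tld U^\theta$ contains all generic points of the reduced scheme $\tld U^\theta_\F$, and equals it. By Nakayama's lemma, $\tld U^\theta$ is flat.

The generic fibre of $X_\tau$ is regular, since the fixed locus of an involution on a regular scheme of characteristic zero is regular. Serre's criterion now gives (2). Finally, at a smooth point of $\tld U$, each $h_{j,i}$ is a unit times a power of $p$. The orders found in Step 3 are thus unchanged on $\tld U^\theta$, which gives (4).
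\end{proof}

\begin{cor}\label{cor:reg}
Let $\tau\in\cT$. The graph $W_\tau$ is connected, and the complement of the regular locus $X_\tau^\circ$ has codimension at least three in $X_\tau$. At the generic point of $D_{\kappa,\kappa'}$ we have $p=tt'$, where $t,t'$ are regular parameters cutting out $C_\kappa$ and $C_{\kappa'}$.
\end{cor}

\begin{proof}
The special fibre is local and Cohen--Macaulay, hence connected in codimension one. This gives the first assertion. A point lying on only one component of the special fibre is regular. The only other points of codimension at most two in $X_\tau$ that lie on the special fibre are the generic points of the $D_{\kappa,\kappa'}$. With $u,l,u'$ as in Proposition \ref{prop:geom}(5b), the function $\frac12(\delta_{u'}-\delta_u)$ is $1$ at $u$ and $0$ at $l$. So the regular scheme $C_\kappa$ is a Cartier divisor at such a point, and the point is regular. The last assertion follows from Proposition \ref{prop:geom}(3).
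\end{proof}

\subsection{A function on a multitype deformation space}
We need one fact that involves several types. It rests on the observation, made in \cite{Le} and \cite[\S3.1]{LLM}, that nearby types fit into a common chart.

\begin{lemma}\label{lem:h}
Let $\tau\in\cT$, let $j\in\cJ$, and let $u$ be an upper label of $\Delta_j(\tau)$. There are a second upper label $u'$ of $\Delta_j(\tau)$ and an element $h\in R$ such that:
\begin{enumerate}
\item on $X_\tau$, the function $h$ has order one along $C_\kappa$ whenever $\kappa_j$ is inner;
\item $h$ vanishes on $X_{\tau'}$ if $\tau'\in\cT$ is obtained from $\tau$ by replacing $\Delta_j(\tau)$ with a triangle that contains $u$ but not $u'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the \'etale $\varphi$-module of the universal lift at the place $\tld v$ to which $j$ belongs. Call a basis of one of its base changes \emph{bounded} if the Frobenius matrices are $(z+p)^{-1}\Phi_i\,\tld w(\tau)_i^*$, where $z\Phi_i$ and $z(z+p)^2\Phi_i^{-1}$ are power series in $z$. The Iwahori group $\cI$ acts on bounded bases. As in \cite[\S1]{Kis}, the orbits are parametrized by a projective $R$-scheme $Y$.

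We claim that $Y\to\Spec R$ is a closed immersion. It suffices to show that, over an $\F$-algebra, any $(g_i)$ relating two bounded bases lies in $\cI$. We have
\[
\tld w(\tau)_i^*\,\varphi(g_{i-1})\,(\tld w(\tau)_i^*)^{-1}=(\Phi'_i)^{-1}g_i\Phi_i.
\]
Let $n\geq0$ be the largest order of a pole of any $g_i$. The right side has a pole of order at most $n+4$. If $n\geq1$ then, since $\tau$ is $9$-deep, the left side has for some $i$ a pole of order at least $pn-(p-10)>n+4$. So $n=0$. If $g_{i-1}$ were not upper triangular modulo $z$, the left side would have a pole of order at least $10$. The same applies to the inverses of the $g_i$, and the claim follows.

Let $\tau'\in\cT$ be obtained from $\tau$ by replacing $\Delta_j(\tau)$ with one of the six triangles containing $u$. Then $\tld w(\tau')^*=\tld x\,\tld w(\tau)^*$, where each $\tld x_i$ lies in a finite parabolic subgroup of $W_a$. So $\tld x_i$ is a monomial matrix with entries among $z^{-1},1,z$. The standard basis over $R^{\tau'}$ is therefore bounded, and $X_{\tau'}\subset Y$.

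Choose a bounded basis over $Y$. On $X_{\tau'}$ it differs from the standard one by an element of $\cI$. Hence $\Phi_j=A'\tld x_j$ there, with $A'$ integral and upper triangular modulo $z$. Conjugate by an element of the normalizer of $\cI$ so that the six possible $\tld x_j$ become the permutation matrices. This only permutes the diagonal entries of $A'$ modulo $z$. Let $h\in R$ lift the constant term of the $(3,3)$ entry of the conjugated $\Phi_j$.

On $X_\tau$, the function $h$ is a unit times some $h_{j,i}$, which gives (1). The last row of $A'|_{z=0}$ is $(0,0,*)$. So $h$ vanishes on $X_{\tau'}$ unless $\tld x_j$ is $1$ or the simple reflection $(12)$. The two corresponding triangles share an edge through the vertex of $u$. Take $u'$ at the other end of this edge.
\end{proof}

\section{Lattices in Deligne--Lusztig representations}\label{sec:lat}

\subsection{Height functions}
Fix $\tau\in\cT$. Let $\Lambda^\tau$ be the image of $\Lambda$ in $\End(\sigma(\tau))$. For each Serre weight $\kappa$, fix a primitive idempotent $e_\kappa\in\Lambda$ such that $\Lambda e_\kappa$ is a projective cover of $\kappa$. For $\kappa\in\JH(\tau)$, let $Z^\kappa\cong\Lambda^\tau e_\kappa$ be a lattice in $\sigma(\tau)$ with cosocle $\kappa$. It is unique up to homothety. The next lemma is the usual description of a graduated order \cite{Ple}, in symmetric form.

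\begin{lemma}\label{lem:height}
There is an integer-valued metric $m$ on $\JH(\tau)$, and for each lattice $Z\subset\sigma(\tau)$ there is a function $\phi_Z:\JH(\tau)\to\Z$, with the following properties.
\begin{enumerate}
\item We have $Z'\subset Z$ if and only if $\phi_{Z'}\geq\phi_Z$, and then $[Z/Z':\kappa]=\frac12(\phi_{Z'}-\phi_Z)(\kappa)$. Sums and intersections of lattices correspond to minima and maxima of functions.
\item The function $\phi_{Z^\kappa}$ is $m(\kappa,\cdot)$ plus a constant.
\item For every $Z$, we have $m(\kappa,\kappa')\equiv\phi_Z(\kappa)-\phi_Z(\kappa')\pmod2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a generator $v_\kappa$ of the line $e_\kappa\sigma(\tau)$, and write $e_\kappa Z=p^{b_Z(\kappa)}\cO v_\kappa$. The function $b_Z$ determines $Z=\sum_\kappa\Lambda e_\kappa Z$.

Realize $U_3(k_v)$ using the identity hermitian matrix. Transposition is then an anti-automorphism of $\rG$. It preserves each conjugacy class, by Lang's theorem, because centralizers in $\GL_3$ are connected. Duality twisted by transposition therefore acts on the lattices in $\sigma(\tau)$. It reverses inclusions and preserves the constituents of quotients. So it sends $b_Z$ to $c-b_Z$ for a function $c$ independent of $Z$.

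Put $\phi_Z=2b_Z-c$ and $m(\kappa,\kappa')=\max_Z(\phi_Z(\kappa')-\phi_Z(\kappa))$. The set of functions $\phi_Z$ is stable under negation, so $m$ is symmetric. The maximum is attained at $Z^\kappa=\Lambda v_\kappa$. If $m(\kappa,\kappa')=0$, then $Z^\kappa$ and $Z^{\kappa'}$ are homothetic, so $\kappa=\kappa'$. The other assertions are immediate.
\end{proof}

In particular, for $\kappa,\sigma,\nu\in\JH(\tau)$,
\begin{equation}\label{eq:index}
[Z^\kappa/\Lambda e_\sigma Z^\kappa:\nu]=\tfrac12\big(m(\kappa,\sigma)+m(\sigma,\nu)-m(\kappa,\nu)\big).
\end{equation}
We isolate the following statement, which is proved in Proposition \ref{prop:edge} under the genericity hypothesis of Theorem \ref{thm:main}.

\begin{property}\label{E}
For every $\tau\in\cT$ and all adjacent $\kappa,\kappa'\in\JH(\tau)$, we have $m(\kappa,\kappa')=1$.
\end{property}

\subsection{Congruences between types}
For a set $S$ of irreducible $E[\rG]$-modules, let $\Ann(S)\subset\Lambda$ be their common annihilator, and put $\Lambda^S=\Lambda/\Ann(S)$.

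\begin{prop}\label{prop:hered}
Assume Property \ref{E}, and let $\tau\in\cT$.
\begin{enumerate}
\item We have $m(\kappa,\kappa')\leq\delta(\kappa,\kappa')$. Equality holds if $\kappa$ is outer or if $\delta(\kappa,\kappa')\leq2$.
\item Let $\sigma^+,\sigma^-\in\JH(\tau)$ be opposite outer weights. Suppose that $\sigma(\tau)\notin S$, and that $S$ includes every other irreducible module whose reduction contains $\sigma^-$. Then the image of $\Ann(S)$ in $\Lambda^\tau$ lies in $\Lambda^\tau e_{\sigma^+}\Lambda^\tau$. Equality holds if $\sigma^+$ occurs in the reduction of no member of $S$.
\end{enumerate}
\end{prop}

\begin{proof}
The inequality $m\leq\delta$ is the triangle inequality. Lemma \ref{lem:height}(3) gives $m\equiv\delta\pmod 2$, and hence equality when $\delta\leq2$.

Write $e_\pm=e_{\sigma^\pm}$. The coefficient of the identity is the linear form $\sum_V\frac{\dim V}{\#\rG}\mathrm{tr}_V$ on $\Lambda$, where $V$ runs over the irreducible modules. It makes $\Lambda$ self-dual. For $V=\sigma(\tau)$, the coefficient $\dim V/\#\rG$ has valuation $-3f$. By (C1) and Proposition \ref{prop:JH}, the mutually dual modules $e_+\Lambda e_-$ and $e_-\Lambda e_+$ have rank one and act only on $\sigma(\tau)$. The product of their generators has trace of valuation $m(\sigma^+,\sigma^-)$ on $\sigma(\tau)$. Hence $m(\sigma^+,\sigma^-)=3f$. For any $\kappa$, we obtain
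\[
3f\leq m(\sigma^+,\kappa)+m(\kappa,\sigma^-)\leq\delta(\sigma^+,\kappa)+\delta(\kappa,\sigma^-)=3f.
\]
This proves (1).

For $x\in e_{\kappa'}\Lambda e_\kappa$ with $xv_\kappa=av_{\kappa'}$, put $w(x)=2\,\mathrm{val}_p(a)+c(\kappa)-c(\kappa')$, in the notation of the preceding proof. This is additive in products. By (1), the image of $e_{\kappa'}\Lambda e_\pm\Lambda e_\kappa$ in $\Lambda^\tau$ is defined by $w\geq\delta(\kappa,\sigma^\pm)+\delta(\kappa',\sigma^\pm)$, and this bound is attained.

Let $x\in e_{\kappa'}\Ann(S)e_\kappa$. Choose $y\in e_\kappa\Lambda e_-\Lambda e_{\kappa'}$ with $w(y)=\delta(\kappa,\sigma^-)+\delta(\kappa',\sigma^-)$. Then $yx$ kills every irreducible module other than $\sigma(\tau)$. So its trace on $\sigma(\tau)$ is divisible by $p^{3f}$, that is, $w(x)+w(y)\geq6f$. By (C1), this says $w(x)\geq\delta(\kappa,\sigma^+)+\delta(\kappa',\sigma^+)$. This proves the inclusion in (2). Under the last hypothesis $e_+\in\Ann(S)$, which gives equality.
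\end{proof}

\section{Patched modules}\label{sec:patch}

\subsection{Patching axioms}
Let $R_\infty=R[\![t_1,\dots,t_g]\!]$ for some $g\geq0$. We keep the notation $X_\tau$, $C_\kappa$ and $D_{\kappa,\kappa'}$ for the pullbacks to $\Spec R_\infty$. Let $\xi_\kappa$ be the generic point of $C_\kappa$.

\begin{defn}\label{def:patched}
A \emph{patched module} for $\rhobar$ is a nonzero finitely generated $R_\infty$-module $M$ with a commuting right action of $\Lambda$, flat over $\Lambda$, such that the exact functor $M(-)=M\otimes_\Lambda-$ has the following properties.
\begin{enumerate}
\item If $Z$ is a lattice in an irreducible $E[\rG]$-module not of the form $\sigma(\tau)$ with $\tau\in\cT$, then $M(Z)=0$.
\item Let $\tau\in\cT$, let $Z\subset\sigma(\tau)$ be a lattice, and let $\kappa\in\JH(\tau)$. Then $M(Z)$ and $M(\kappa)$ are zero or maximal Cohen--Macaulay, over $X_\tau$ and over its special fibre respectively.
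\end{enumerate}
\end{defn}

\subsection{Serre weights}

\begin{prop}\label{prop:weights}
Let $M$ be a patched module. Suppose that $\rhobar$ is tame or that Property \ref{E} holds. Then there is $d\geq1$ such that $M(\kappa)$ is free of rank $d$ over $C_\kappa$ for $\kappa\in W(\rhobar)$, and $M(\kappa)=0$ for all other Serre weights.
\end{prop}

We call $d$ the \emph{rank} of $M$.

\begin{proof}
If $M(\kappa)\neq0$, then every irreducible module whose reduction contains $\kappa$ comes from $\cT$. The support of $M(\kappa)$ is a union of components $C_{\kappa'}$, where $\kappa'$ belongs to all these types. So $\kappa'\preceq\kappa$ by (C2). Let $\ell(\kappa,\kappa')$ be the length of $M(\kappa)$ at $\xi_{\kappa'}$. Let $d_\tau$ be the generic rank of $M(Z)$ on the integral scheme $X_\tau$, for a lattice $Z\subset\sigma(\tau)$. Since $p$ is a uniformizer at $\xi_{\kappa'}$,
\begin{equation}\label{eq:rank}
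d_\tau=\sum_{\kappa\in\JH(\tau),\ \kappa\succeq\kappa'}\ell(\kappa,\kappa')\qquad(\kappa'\in W_\tau).
\end{equation}
We claim that $\ell(\kappa,\kappa')=0$ whenever $\kappa\neq\kappa'$.

Suppose first that $\rhobar$ is tame. If $\kappa\in W(\rhobar)$ is outer in $\tau$, then $d_\tau=\ell(\kappa,\kappa)$. Two adjacent weights with different vertices are both outer in some type, and such pairs connect $W(\rhobar)$. So $\ell(\kappa,\kappa)$ is constant on $W(\rhobar)$. Each $\tau\in\cT$ has an outer weight in $W(\rhobar)$: take any element of $W_\tau$ and make its inner coordinates upper. Hence $d_\tau$ equals the same constant, and the claim follows from \eqref{eq:rank}.

Now assume Property \ref{E}. Let $\kappa\succeq\kappa'\in W(\rhobar)$, with $\kappa_j\neq\kappa'_j$. Choose a type $\tau$ in which $\kappa$ is outer. Then $\kappa'\in W_\tau$, and $\kappa'_j$ is inner. Take $u'$ and $h$ as in Lemma \ref{lem:h}, with $u=\kappa_j$. Let $\sigma^+=\kappa[u']$, and let $\sigma^-$ be its opposite. Let $S$ be the set of irreducible modules other than $\sigma(\tau)$ whose reduction contains $\sigma^-$.

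By (C1), a member of $S$ that also contains $\kappa$ agrees with $\tau$ away from $j$, and its $j$-th triangle contains $u$ but not $u'$. So $h$ kills $M(\Lambda^Se_\kappa)$. This means that $hM(\Lambda e_\kappa)\subset M(\Ann(S)e_\kappa)$. Projecting to $\sigma(\tau)$ and using Proposition \ref{prop:hered}(2), we obtain
\[
hM(Z^\kappa)\subset M(\Lambda e_{\sigma^+}Z^\kappa)\subset M(Z^\kappa).
\]
By \eqref{eq:index}, a weight $\nu$ occurs in $Z^\kappa/\Lambda e_{\sigma^+}Z^\kappa$ with multiplicity $1+\frac12(\delta_{u'}-\delta_u)(\nu_j)$. This is $2$ if $\nu_j=u$ and $1$ if $\nu_j=\kappa'_j$. By \eqref{eq:rank}, the middle module therefore has colength at least $d_\tau+\ell(\kappa,\kappa')$ in $M(Z^\kappa)$ at $\xi_{\kappa'}$. The left module has colength $d_\tau$, because $h$ is a uniformizer there. The claim follows.

Thus $M(\kappa)=0$ for $\kappa\notin W(\rhobar)$. For $\kappa\in W(\rhobar)$, the module $M(\kappa)$ is supported on $C_\kappa$. It has no embedded points and the special fibre is reduced, so it is a module over $C_\kappa$. Since $C_\kappa$ is regular, it is free, of rank $d_\tau$ for every $\tau$ containing $\kappa$. Adjacent weights share a type and $W(\rhobar)$ is connected, so the rank is constant. It is positive because $M\neq0$.
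\end{proof}

For a function $b:\JH(\tau)\to\Z$, write $[b]=\sum_{\kappa\in W_\tau}b(\kappa)C_\kappa$. Constant functions give principal divisors. In the situation of Proposition \ref{prop:weights}, the modules $M(Z)$ are reflexive, and only the weight $\kappa$ survives at $\xi_\kappa$. Comparing stalks in codimension one gives
\begin{equation}\label{eq:twist}
M(Z')=M(Z)\big(-[\tfrac12(\phi_{Z'}-\phi_Z)]\big)
\end{equation}
inside $M(\sigma(\tau))$, for all lattices $Z,Z'\subset\sigma(\tau)$.

\begin{cor}\label{cor:edge}
Suppose that $\rhobar$ is tame and admits a patched module. If $\tau\in\cT$ and $\kappa,\kappa'\in W_\tau$ are adjacent, then $m(\kappa,\kappa')=1$.
\end{cor}

\begin{proof}
Suppose that $m(\kappa,\kappa')\geq2$. For $a=1,2$, put $Z_a=\Lambda e_{\kappa'}Z^\kappa+p^aZ^\kappa$. By \eqref{eq:index}, the quotient $Z^\kappa/Z_a$ contains $\kappa$ exactly $a$ times and does not contain $\kappa'$. Localize at the generic point of $D_{\kappa,\kappa'}$, and let $N$ be the stalk of $M(Z^\kappa)$. With $t,t'$ as in Corollary \ref{cor:reg}, the stalk of $M(Z_a)$ is $t^aN$, by \eqref{eq:twist}. But $Z_1=Z_2+pZ^\kappa$, so exactness gives $tN=t(t,t')N$. This contradicts Nakayama's lemma.
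\end{proof}

\subsection{Freeness}

\begin{prop}\label{prop:free}
Assume Property \ref{E}. Let $M$ be a patched module of rank $d$, let $\tau\in\cT$, and let $\sigma\in\JH(\tau)$ be upper. Then $M(Z^\sigma)$ is free of rank $d$ over $X_\tau$.
\end{prop}

\begin{proof}
\emph{Step 1: a divisor attached to an edge.} Let $N$ be a reflexive sheaf on $X=X_\tau$. By Corollary \ref{cor:reg}, it is locally free in codimension at most two. So $\det N|_{C_\kappa}$ is a line bundle outside codimension two in the regular scheme $C_\kappa$. It extends uniquely to a line bundle $\cN_\kappa$ on $C_\kappa$.

Let $\kappa,\kappa'\in W_\tau$ be adjacent, and put $D=D_{\kappa,\kappa'}$. The restrictions of $\cN_\kappa$ and $\cN_{\kappa'}$ to $D$ are identified at its generic point. Define a divisor $\epsilon(N)$ on $D$ by
\[
\cN_{\kappa'}|_D=\cN_\kappa|_D(\epsilon(N)).
\]
Suppose that $N$ has rank $d$, and that $s_1,\dots,s_d\in N$ generate it at the generic point of $D$. Then $s_1\wedge\dots\wedge s_d$ has effective divisors $G_\kappa$ on $C_\kappa$ and $G_{\kappa'}$ on $C_{\kappa'}$, and
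\begin{equation}\label{eq:G}
G_{\kappa'}|_D=G_\kappa|_D+\epsilon(N).
\end{equation}

Take $N=M(Z^\kappa)$, and let the $s_i$ lift a basis of its quotient $M(\kappa)$. Wherever $N$ is locally free, the surjection $N|_{C_\kappa}\to M(\kappa)$ is an isomorphism. So $G_\kappa=0$. Using \eqref{eq:G}, and then exchanging $\kappa$ and $\kappa'$, we obtain
\begin{equation}\label{eq:ineq}
\epsilon(M(Z^\kappa))\geq0\geq\epsilon(M(Z^{\kappa'})).
\end{equation}

\emph{Step 2: $\epsilon(M(Z^\sigma))=0$.} Put $\partial b=\epsilon(\cO_X([b]))$. Then $\epsilon(N([b]))=\epsilon(N)+d\,\partial b$. The map $\partial$ is additive, and it vanishes when $[b]$ is principal. It depends only on the values of $b$ at $\kappa$, $\kappa'$ and their neighbours. If $b(\kappa)=b(\kappa')=0$, then
\begin{equation}\label{eq:partial}
\partial b=\sum_{\nu'}b(\nu')D_{\kappa',\nu'}|_D-\sum_{\nu}b(\nu)D_{\kappa,\nu}|_D,
\end{equation}
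where $\nu'\neq\kappa$ and $\nu\neq\kappa'$ run over the neighbours of $\kappa'$ and $\kappa$. Since $\partial$ kills constants, we may apply it to functions with values in a coset of $\Z$.

We show that $\epsilon$ takes the same value on $M(Z^\sigma)$, $M(Z^\kappa)$ and $M(Z^{\kappa'})$. By \eqref{eq:twist} and Proposition \ref{prop:hered}(1), it suffices to show that $\partial$ kills $\frac12(\delta_\sigma-\delta_\kappa)$ and $\frac12(\delta_{\kappa'}-\delta_\kappa)$. Say that $\kappa,\kappa'$ differ in the coordinate $j$, with $\kappa_j=u$ upper and $\kappa'_j=l$ lower.

A function of a single coordinate other than $j$ is killed by $\partial$, by \eqref{eq:partial} and Proposition \ref{prop:geom}(5a). The $j$-th term of $\frac12(\delta_\sigma-\delta_\kappa)$ is principal, by Proposition \ref{prop:geom}(4). This deals with the first function.

For the second, choose an upper label $u'\neq u$ of $\Delta_j(\tau)$ adjacent to $l$. By Proposition \ref{prop:geom}(4), we may replace $\frac12(\delta_l-\delta_u)$ by $b=\frac12(1+\delta_l-\delta_{u'})$. Then $b(u)=b(l)=0$. Among the neighbours of $l$, the function $b$ is $1$ at $u'$ and $0$ elsewhere. Among the neighbours $l'\neq l$ of $u$, it is $1$ if $l'$ is adjacent to $u'$ and $0$ otherwise. So $\partial b=0$, by \eqref{eq:partial} and Proposition \ref{prop:geom}(5b).

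The three values of $\epsilon$ therefore agree. By \eqref{eq:ineq}, they vanish.

\emph{Step 3: propagation.} The graph $W_\tau$ is a product of connected graphs. Each factor either contains an upper label or is a single lower label. Choose $\kappa_0\in W_\tau$ which is upper in as many coordinates as possible. By \eqref{eq:twist} and Proposition \ref{prop:geom}(4), the isomorphism class of $M(Z^\sigma)$ is the same for all upper $\sigma$. So we may assume that $\sigma$ agrees with $\kappa_0$ wherever $\kappa_0$ is upper.

Then $\delta(\sigma,\nu)=\delta(\sigma,\kappa_0)+\delta(\kappa_0,\nu)$ for all $\nu\in W_\tau$. By \eqref{eq:index} and Proposition \ref{prop:hered}(1), no such $\nu$ occurs in $Z^\sigma/\Lambda e_{\kappa_0}Z^\sigma$. Hence $N=M(Z^\sigma)$ is isomorphic to $M(Z^{\kappa_0})$.

Choose $s_1,\dots,s_d\in N$ lifting a basis of $M(\kappa_0)$, so that $G_{\kappa_0}=0$. Suppose that $G_\kappa=0$ and that $\kappa'\in W_\tau$ is adjacent to $\kappa$. Then the $s_i$ generate $N$ at the generic point of $D_{\kappa,\kappa'}$. By \eqref{eq:G} and Step 2, the effective divisor $G_{\kappa'}$ misses $D_{\kappa,\kappa'}$. In particular it misses the closed point, so it is zero. By connectedness, $G_\kappa=0$ for all $\kappa\in W_\tau$.

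Thus $s:\cO_X^d\to N$ is an isomorphism at every point of the special fibre that has codimension at most two in $X$. Every prime divisor of $X$ contains such a point, by Krull's principal ideal theorem. So $s$ is an isomorphism in codimension one. Since both sheaves are reflexive, it is an isomorphism.
\end{proof}

Write $M^\tau=M(\Lambda^\tau)$ and $M^S=M(\Lambda^S)$. These are $R_\infty[\rG]$-module quotients of $M$.

\begin{cor}\label{cor:single}
Assume Property \ref{E}. The isomorphism class of the $R_\infty[\rG]$-module $M^\tau$ depends only on the rank $d$, and its endomorphism ring is $\Mat_d(\cO(X_\tau))$.
\end{cor}

\begin{proof}
We have $M^\tau[1/p]=M(\sigma(\tau))\otimes_E\sigma(\tau)^*$. Let $M'$ be another patched module of rank $d$, and let $\sigma$ be upper. By \eqref{eq:twist}, any $R_\infty$-linear map $M(Z^\sigma)\to M'(Z^\sigma)$ carries $M(Z)$ into $M'(Z)$ for every lattice $Z$. The left module $\Lambda^\tau$ is a direct sum of lattices. So
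\[
\Hom_{R_\infty[\rG]}(M^\tau,M'^\tau)=\Hom_{R_\infty}(M(Z^\sigma),M'(Z^\sigma)),
\]
compatibly with composition. Now apply Proposition \ref{prop:free}.
\end{proof}

\section{Locality results}\label{sec:loc}

\subsection{Uniqueness of patched modules}
We assume Property \ref{E} throughout this subsection.

\begin{lemma}\label{lem:lift}
Let $M$ be a patched module, let $\tau\in\cT$, and let $\sigma^+\in\JH(\tau)$ be outer. Put $J=\Lambda^\tau e_{\sigma^+}\Lambda^\tau$ and $\ovl M=M(\Lambda^\tau/J)$. Then every $R_\infty[\rG]$-linear endomorphism of $\ovl M$ lifts to $M^\tau$, and every automorphism lifts to an automorphism.
\end{lemma}

\begin{proof}
We may assume that $\ovl M\neq0$. Put $X=X_\tau$, and consider the effective divisor $B=[\delta_{\sigma^+}]$.

\emph{The scheme $B$ is Cohen--Macaulay.} Consider the outer weights $\nu$ such that $\nu_j=\sigma^+_j$ when $\sigma^+_j$ is lower, and $\nu_j$ is upper otherwise. Their mutual distances are even. So the lattices $Z^\nu$ can be scaled to have height functions $\delta_\nu+c_0$, with a common constant $c_0$. Their intersection $Z$ has height function $c_0+\sum_j\phi_j$, where
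\[
\phi_j=\delta_{\sigma^+_j}\ \text{ if $\sigma^+_j$ is lower},\qquad
\phi_j=\max_u\delta_u=\sum_u\delta_u-2\ \text{ otherwise}.
\]
Here $u$ runs over the three upper labels of $\Delta_j(\tau)$.

Let $\sigma^-$ be opposite to $\sigma^+$, and let $\sigma_j$ be whichever of $\sigma_j^\pm$ is upper. In the first case, $\frac12(\phi_j-\delta_{\sigma_j})$ differs from $\delta_{\sigma_j^+}$ by a constant, by (C1). In the second case, the difference is a constant plus $\sum_u\frac12(\delta_u-\delta_{\sigma_j})$. Now \eqref{eq:twist} and Propositions \ref{prop:geom}(4) and \ref{prop:free} give $M(Z)\cong\cO_X(-B)^{\oplus d}$. So $\cO_X(-B)$ is maximal Cohen--Macaulay, and $\cO_B=\cO_X/\cO_X(-B)$ is Cohen--Macaulay.

\emph{An endomorphism gives a matrix over $\cO_B$.} Put $\nabla=Z^{\sigma^-}$. By \eqref{eq:index} and (C1), each $\kappa$ occurs in $\nabla/J\nabla$ with multiplicity $\delta(\sigma^+,\kappa)$. Hence
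\[
\ovl M\otimes_\Lambda\nabla=M(\nabla/J\nabla)=(\mathcal F/\mathcal F(-B))^{\oplus d}
\]
for a reflexive sheaf $\mathcal F$ of rank one, which is invertible on $X^\circ_\tau$. An endomorphism $\alpha$ of $\ovl M$ acts on this module. Over $X_\tau^\circ$, it does so through a $d\times d$ matrix of sections of $\cO_B$. The complement of $X_\tau^\circ$ has codimension at least two in the Cohen--Macaulay scheme $B$, so the entries extend to $B$. Lift the matrix to $\tld\alpha\in\Mat_d(\cO(X))=\End(M^\tau)$.

\emph{The matrix $\tld\alpha$ induces $\alpha$.} The module $\ovl M$ is filtered by modules $M(\kappa)$. So it suffices to compare the two endomorphisms at each $\xi=\xi_\kappa$. Only the weight $\kappa$ survives at $\xi$, so $\ovl M_\xi$ is generated over $\Lambda$ by
\[
\ovl M_\xi e_\kappa=M(Z^\kappa/JZ^\kappa)_\xi.
\]
Identify $Z^\kappa$ with $\Lambda e_\kappa\nabla$. The induced map $M(Z^\kappa/JZ^\kappa)_\xi\to M(\nabla/J\nabla)_\xi$ is surjective. By \eqref{eq:index}, both sides have length $d\,\delta(\sigma^+,\kappa)$, so it is bijective. The endomorphisms $\alpha$ and $\tld\alpha$ commute with this map and agree on its target. So they agree on $\ovl M_\xi$.

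Finally, if $\alpha$ is invertible then so is its matrix over the nonzero local ring $\cO_B$. Hence $\tld\alpha$ is invertible.
\end{proof}

\begin{thm}\label{thm:unique}
Assume Property \ref{E}.
\begin{enumerate}
\item Any two patched modules over $R_\infty$ of the same rank are isomorphic as $R_\infty[\rG]$-modules.
\item If $\rhobar$ admits a patched module, then it admits a patched module $\Mloc$ of rank one over $R$, unique up to isomorphism. Every patched module of rank $d$ is isomorphic to $(\Mloc\otimes_RR_\infty)^{\oplus d}$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Let $M,M'$ be patched modules of rank $d$. With $\lambda$ as in (C3), enumerate $\cT=\{\tau_1,\tau_2,\dots\}$ so that $\sum_j\lambda(\Delta_j(\tau_n))$ is nondecreasing in $n$. Let $M_n=M^{\{\sigma(\tau_1),\dots,\sigma(\tau_n)\}}$, and define $M'_n$ likewise. By flatness, $M^S$ is the largest $\cO$-torsion free quotient of $M$ whose generic fibre involves only members of $S$. So it depends only on those members of $S$ that come from $\cT$. In particular $M_{\#\cT}=M$.

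We show that every isomorphism $M_{n-1}\to M'_{n-1}$ lifts to an isomorphism $M_n\to M'_n$. Put $\tau=\tau_n$, and let $\sigma^\pm\in\JH(\tau)$ be the opposite outer weights given by (C3). Let $S$ consist of $\sigma(\tau_1),\dots,\sigma(\tau_{n-1})$, together with all irreducible modules that do not come from $\cT$ and whose reduction does not contain $\sigma^+$. By (C1) and (C3), the set $S$ satisfies all the hypotheses of Proposition \ref{prop:hered}(2). So the image of $\Ann(S)$ in $\Lambda^\tau$ is $J=\Lambda^\tau e_{\sigma^+}\Lambda^\tau$. We obtain an exact sequence of bimodules
\[
0\to\Lambda^{S\cup\{\sigma(\tau)\}}\to\Lambda^S\oplus\Lambda^\tau\to\Lambda^\tau/J\to0.
\]
Applying $M(-)$ gives
\begin{equation}\label{eq:glue}
M_n=M_{n-1}\times_{\ovl M}M^\tau,
\end{equation}
and similarly for $M'$.

By Corollary \ref{cor:single}, there is an isomorphism $M^\tau\to M'^\tau$. It and the given isomorphism $M_{n-1}\to M'_{n-1}$ induce two isomorphisms $\ovl M\to\ovl M{}'$. By Lemma \ref{lem:lift}, we can alter the first by an automorphism of $M^\tau$ so that the two agree. They then glue to the required lift. Starting from $M_0=M'_0=0$, this proves (1).

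(2) Let $M$ be a patched module of rank $d$. The sequence $t_1,\dots,t_g$ is regular on each nonzero $M(\kappa)$ and $M(Z)$. So $M/(t_1,\dots,t_g)$ is a patched module of rank $d$ over $R$, and we may assume that $g=0$. By \eqref{eq:glue} and Lemma \ref{lem:lift}, the map
\[
\End_{R[\rG]}(M)\to\End_{R[\rG]}(M_1)=\Mat_d(R^{\tau_1})
\]
is surjective. Its source is a finite algebra over the complete local ring $R$, so an idempotent of rank one lifts to an idempotent. The corresponding summand of $M$ is a patched module $\Mloc$ of rank one. The remaining assertions follow from (1).
\end{proof}

\begin{rmk}\label{rmk:construct}
The proof gives a local construction of $\Mloc$. For each $\tau$, the module $(\Mloc)^\tau$ is the sum of fractional ideals of $R^\tau$ prescribed by \eqref{eq:twist}, starting from $\Mloc(Z^\sigma)=R^\tau$ for an upper weight $\sigma$. One then forms the fibre products \eqref{eq:glue} in turn, using at each stage any isomorphism between the two quotients. Patching is needed only to know that such isomorphisms exist.
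\end{rmk}

\subsection{Global applications}
We return to the setting of the introduction. Call a finite place $v\nmid p$ \emph{bad} if it ramifies in $F$, if $U_v$ is not hyperspecial, or if $\mathcal W_v$ is nontrivial.

\begin{defn}\label{def:unob}
The level $(U^p,\mathcal W)$ is \emph{unobstructed} if the following holds at each bad place $v$. The lifting ring of the $L$-homomorphism $\rbar|_{G_{F_v^+}}$ has a quotient $R_v\cong\cO[\![x_1,\dots,x_9]\!]$ through which factor all lifts that arise from automorphic forms on $H$ with level $U_v$ and coefficients $\mathcal W_v$ at $v$.
\end{defn}

\begin{prop}\label{prop:patch}
Suppose that $\rbar|_{G_{F(\zeta_p)}}$ is absolutely irreducible and that $\rhobar$ is $11$-generic. Then $\rhobar$ admits a patched module $M$ such that $M(\kappa)\neq0$ if and only if $\Hom_K(\kappa,\pi(\rbar))\neq0$. If the level is unobstructed, we may choose $M$ together with a surjection of $R$-algebras $R_\infty\to\bT$ and an isomorphism
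\[
M\otimes_{R_\infty}\bT\cong\big(S(E/\cO)_\fm^{K_1}\big)^\vee.
\]
\end{prop}

\begin{proof}
We use the Taylor--Wiles--Kisin construction, retaining the action of $\rG$ as in \cite[\S2]{CEGGPS}. The construction does not require the bad places or the places above $p$ to split in $F$; see \cite{KM} and \cite[\S3]{LTXZZ}. We check its inputs.

Since $[F(\zeta_p):F]=p-1>3$, the group $\GL_3(F)$ has no element of order $p$. So the spaces of forms are projective over the relevant group rings, at any level. Since $p\geq8$, the group $\rbar(G_{F(\zeta_p)})$ is adequate \cite[Appendix]{Tho}. At a bad place we use $R_v$ if the level is unobstructed. Otherwise we use the $\cO$-flat reduced quotient of the whole lifting ring, which has relative dimension $9$ \cite{BG}.

Let $R^p$ be the power series ring, in the patching variables, over the completed tensor product of these local rings. The construction gives a finite $R\widehat\otimes R^p$-module $M$. It is finite projective over $S_\infty[\rG]$, for a power series ring $S_\infty$ over $\cO$ acting through $R\widehat\otimes R^p$. Its quotient by the augmentation ideal of $S_\infty$ is $(S(E/\cO)_\fm^{K_1})^\vee$. Moreover $\dim S_\infty=\dim R^\tau\widehat\otimes R^p$ for $\tau\in\cT$.

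Suppose that an irreducible $E[\rG]$-module $V$ occurs in $\Pi_p^{K_1}$, for an automorphic representation $\Pi$ of $H$ contributing to the construction. Let $V$ lie in the Lusztig series of $R_s(\mu)$. At an inert place, the base change of \cite{Rog} is compatible with Shintani base change of depth zero types \cite{AL}. By local-global compatibility \cite{Car}, the Galois representation of $\Pi$ is therefore potentially semistable above $p$, of weight $\eta$ and of the tame type attached to $t_\mu s$.

Since $\rhobar$ is $11$-generic, this type is at least $4$-generic by \cite[\S3.3]{LLL}. The argument there uses only the existence of a Breuil--Kisin module of the given type and height, so it covers potentially semistable lifts. Hence $V=R_s(\mu)$, and the lift is potentially crystalline. By fact (i) in the proof of Proposition \ref{prop:geom}, the type has a presentation in $\tld w(\rhobar)\Adm(\eta)$ at each $\tld v$. This presentation is unique, so at inert places it is a double. Base change is injective on Lusztig series, and we conclude that $V=\sigma(\tau)$ for some $\tau\in\cT$.

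This proves Definition \ref{def:patched}(1). It also shows that $R$ acts on $M(Z)$ through $R^\tau$ for $Z\subset\sigma(\tau)$. The modules $M(Z)$ and $M(\kappa)$ are free over $S_\infty$ and $S_\infty/p$, which gives the Cohen--Macaulay properties.

If the level is unobstructed, $R^p$ is a power series ring over $\cO$, and we take $R_\infty=R\widehat\otimes R^p$. In general, we restrict scalars along a Noether normalization $\cO[\![t_1,\dots,t_g]\!]\to R^p$, which preserves depths and dimensions.
\end{proof}

\begin{lemma}\label{lem:global}
Let $\tld w\in\tld W^\cJ$ be $11$-deep. After enlarging $\F$, there is a tame $\rhobar'$ with $\tld w(\rhobar')=\tld w$ that admits a patched module.
\end{lemma}

\begin{proof}
For $v\mid p$, the element $\tld w_v$ determines a maximal torus of $H(k_v)$ and a character $\theta_v$ of it. The torus is the reduction of the norm one torus of $L_v^+\otimes_{F^+}F$ over $L_v^+$, for an unramified cubic \'etale algebra $L_v^+/F_v^+$. The type of $\tld w_v$ is induced from the character $x\mapsto\theta_v(x/x^c)$.

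Choose a place $v_0\nmid p$ of $F^+$ that splits completely in $F(\zeta_p)$, with residue field of order $q$. Choose a totally real cubic extension $L^+/F^+$ that is inert at $v_0$ and has the completions $L_v^+$ above $p$. Put $L=L^+F$, and let $T_L$ be the norm one torus of $L/L^+$, viewed over $F^+$. The group $T_L(F^+\otimes\mathbb R)$ is compact. So, by shrinking the level at an auxiliary place, we can find an automorphic character $\psi$ of $T_L$ with the following properties.
\begin{itemize}
\item Its weights are $1,0,-1$ at the three places above each infinite place of $F^+$.
\item It is tame at each $v\mid p$, and its $p$-adic avatar reduces to $\ovl\theta_v$ on the maximal compact subgroup.
\item It has order $q^2+q+1$ on the maximal compact subgroup at $v_0$.
\end{itemize}

Let $\chi(x)=\psi(x/x^c)$, a Hecke character of $L$. Its automorphic induction to $\GL_{3/F}$ exists by \cite{JPSS}. It is conjugate self-dual and cohomological of weight zero, and it is cuspidal because it is supercuspidal at $v_0$. It therefore descends to $H$ \cite[\S\S13.3, 14.6]{Rog}.

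Let $\rbar'$ be the residual representation, which is induced from $G_L$. It is tame above $p$, with the required restriction to inertia. Since $q\equiv1\pmod p$, the integer $q^2+q+1$ is prime to $p$. So $\rbar'$ is absolutely irreducible on a decomposition group at $v_0$, which lies in $G_{F(\zeta_p)}$. Now apply Proposition \ref{prop:patch} at a level where $\rbar'$ is modular.
\end{proof}

\begin{prop}\label{prop:edge}
If $\rhobar$ is $11$-generic at the split places and $15$-generic at the inert places, then Property \ref{E} holds.
\end{prop}

\begin{proof}
The lattice $Z^\kappa$ is a tensor product over the places $v\mid p$. So $m$ is the sum of the metrics attached to the factors $\tau_v$, and we may treat one place at a time. For split $v$ the type $\tau_v$ is $9$-deep. The assertion is then part of \cite[Theorem 4.1.9]{LLLM2}, with the genericity bound of \cite[Proposition 5.3.2]{Wild}: if $Z^{\kappa'}\subset Z^\kappa$ is a saturated inclusion, so is $p^{\delta(\kappa,\kappa')}Z^\kappa\subset Z^{\kappa'}$.

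Let $v$ be inert, and let $\kappa,\kappa'\in\JH(\tau_v)$ be adjacent. The weights of $\tau_v$ are $11$-deep. For $j\in\cJ_v$, the vertices of $\kappa_j$ and $\kappa'_j$ are vertices of a single triangle $\Delta'_j$, which is $\Delta_j(\tau)$ or one of its three neighbours. The vertices of $\Delta'_j$ are $11$-deep, and $\kappa_j,\kappa'_j\in\Sigma^?(\Delta'_j)$. For $j\notin\cJ_v$, put $\Delta'_j=\Delta_j(\rhobar)$.

By Lemma \ref{lem:global}, there is an $11$-generic tame $\rhobar'$ with triangles $\Delta'_j$ that admits a patched module. Extend $\tau_v$ to a type by using the $\Delta'_j$ at the other places. Extend $\kappa$ and $\kappa'$ by the same upper labels of those triangles. Corollary \ref{cor:edge}, whose proof does not use Property \ref{E}, applies to $\rhobar'$ and gives $m(\kappa,\kappa')=1$. Enlarging $\F$ does not change $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
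Let $M$ be as in Proposition \ref{prop:patch}. By Proposition \ref{prop:edge} and Theorem \ref{thm:unique}, we have $M\cong(\Mloc\otimes_RR_\infty)^{\oplus d}$ for some $d\geq1$. Tensoring with $\bT$ over $R_\infty$ gives the first isomorphism. Reducing modulo $\fm$ and dualizing gives the second. Finally, $\Hom_\rG(\kappa,D_0(\rhobar))$ is dual to $\Mloc(\kappa)\otimes_R\F$. By Proposition \ref{prop:weights}, this space has dimension one if $\kappa\in W(\rhobar)$ and is zero otherwise.
\end{proof}

Propositions \ref{prop:weights}, \ref{prop:patch} and \ref{prop:edge} also show that, under the first two hypotheses of Theorem \ref{thm:main} alone, the Serre weights in the $K$-socle of $\pi(\rbar)$ are exactly the elements of $W(\rhobar)$.

\begin{thebibliography}{CEGGPS}

\bibitem[AL]{AL} J.~D. Adler and J.~M. Lansky, \emph{Depth-zero base change for unramified $U(2,1)$}, J. Number Theory \textbf{114} (2005).

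\bibitem[AJS]{AJS} H.~H. Andersen, J.~C. Jantzen and W.~Soergel, \emph{Representations of quantum groups at a $p$-th root of unity and of semisimple groups in characteristic $p$: independence of $p$}, Ast\'erisque \textbf{220} (1994).

\bibitem[BG]{BG} R.~Bellovin and T.~Gee, \emph{$G$-valued local deformation rings and global lifts}, Algebra Number Theory \textbf{13} (2019).

\bibitem[BHHMS]{BHHMS} C.~Breuil, F.~Herzig, Y.~Hu, S.~Morra and B.~Schraen, \emph{Gelfand--Kirillov dimension and mod $p$ cohomology for $\GL_2$}, Invent. Math. \textbf{234} (2023).

\bibitem[Car]{Car} A.~Caraiani, \emph{Monodromy and local-global compatibility for $l=p$}, Algebra Number Theory \textbf{8} (2014).

\bibitem[CEGGPS]{CEGGPS} A.~Caraiani, M.~Emerton, T.~Gee, D.~Geraghty, V.~Pa\v{s}k\=unas and S.~W. Shin, \emph{Patching and the $p$-adic local Langlands correspondence}, Camb. J. Math. \textbf{4} (2016).

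\bibitem[CPS]{CPS} E.~Cline, B.~Parshall and L.~Scott, \emph{Integral and graded quasi-hereditary algebras, I}, J. Algebra \textbf{131} (1990).

\bibitem[EGS]{EGS} M.~Emerton, T.~Gee and D.~Savitt, \emph{Lattices in the cohomology of Shimura curves}, Invent. Math. \textbf{200} (2015).

\bibitem[GHS]{GHS} T.~Gee, F.~Herzig and D.~Savitt, \emph{General Serre weight conjectures}, J. Eur. Math. Soc. \textbf{20} (2018).

\bibitem[HW]{HW} Y.~Hu and H.~Wang, \emph{Multiplicity one for the mod $p$ cohomology of Shimura curves: the tame case}, Math. Res. Lett. \textbf{25} (2018).

\bibitem[JPSS]{JPSS} H.~Jacquet, I.~Piatetski-Shapiro and J.~Shalika, \emph{Automorphic forms on $\GL(3)$, II}, Ann. of Math. \textbf{109} (1979).

\bibitem[Kis]{Kis} M.~Kisin, \emph{Potentially semi-stable deformation rings}, J. Amer. Math. Soc. \textbf{21} (2008).

\bibitem[KM]{KM} K.~Kozio{\l} and S.~Morra, \emph{Serre weight conjectures for $p$-adic unitary groups of rank $2$}, Algebra Number Theory \textbf{16} (2022).

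\bibitem[Le]{Le} D.~Le, \emph{Multiplicity one for wildly ramified representations}, Algebra Number Theory \textbf{13} (2019).

\bibitem[LLL]{LLL} D.~Le, B.~V. Le Hung and B.~Levin, \emph{Weight elimination in Serre-type conjectures}, Duke Math. J. \textbf{168} (2019).

\bibitem[LLLM20]{LLLM2} D.~Le, B.~V. Le Hung, B.~Levin and S.~Morra, \emph{Serre weights and Breuil's lattice conjecture in dimension three}, Forum Math. Pi \textbf{8} (2020).

\bibitem[LLLM23]{MLM} \bysame, \emph{Local models for Galois deformation rings and applications}, Invent. Math. \textbf{231} (2023).

\bibitem[LLLM24a]{Wild} \bysame, \emph{Serre weights for three-dimensional wildly ramified Galois representations}, Algebra Number Theory \textbf{18} (2024).

\bibitem[LLLM24b]{DL} \bysame, \emph{Generic decompositions of Deligne--Lusztig representations}, arXiv:2405.18002.

\bibitem[LLM]{LLM} D.~Le, B.~V. Le Hung and S.~Morra, \emph{$K_1$-invariants in the mod $p$ cohomology of $U(3)$ arithmetic manifolds}, arXiv:2403.09843.

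\bibitem[LMS]{LMS} D.~Le, S.~Morra and B.~Schraen, \emph{Multiplicity one at full congruence level}, J. Inst. Math. Jussieu \textbf{21} (2022).

\bibitem[LTXZZ]{LTXZZ} Y.~Liu, Y.~Tian, L.~Xiao, W.~Zhang and X.~Zhu, \emph{Deformation of rigid conjugate self-dual Galois representations}, arXiv:2108.06998.

\bibitem[Ple]{Ple} W.~Plesken, \emph{Group rings of finite groups over $p$-adic integers}, Lecture Notes in Math. \textbf{1026}, Springer, 1983.

\bibitem[Rog]{Rog} J.~Rogawski, \emph{Automorphic representations of unitary groups in three variables}, Ann. of Math. Studies \textbf{123}, Princeton University Press, 1990.

\bibitem[Tho]{Tho} J.~Thorne, \emph{On the automorphy of $l$-adic Galois representations with small residual image}, with an appendix by R.~Guralnick, F.~Herzig, R.~Taylor and J.~Thorne, J. Inst. Math. Jussieu \textbf{11} (2012).

\end{thebibliography}

\end{document}
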